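\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{microtype}

\makeatletter
\renewcommand\subsection{%
  \@startsection{subsection}{2}{\z@}%
    {1.6ex \@plus .6ex \@minus .2ex}%
    {-1em}%
    {\normalfont\normalsize\bfseries}%
}
\makeatother
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\title{The optimal exponent for incidences\\ between $n$ points and $n$ circles}
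\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We prove that $n$ points and $n$ circles in the plane have at most
$n^{4/3+o(1)}$ incidences. The exponent is optimal and replaces the
previous exponent $15/11$. We also bound the incidences between $m$ points
and $n$ circles or vertical parabolas. For parabolas, the bound is optimal
up to a factor $m^\eps$ for all $m$ and $n$.
\end{abstract}

\section{Introduction}

\subsection{Results}
For a finite set $P\subset\R^2$ and a finite set $\Gamma$ of plane curves,
let $I(P,\Gamma)$ be the number of pairs $(p,\gamma)\in P\times\Gamma$ with
$p\in\gamma$. By a \emph{parabola} we mean the graph of a polynomial of
degree at most two.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a constant $C_\eps$ with the following
property. If $P$ is a set of $m$ points in $\R^2$, and $\Gamma$ is a set of
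$n$ circles or a set of $n$ parabolas, then
\begin{equation}\label{eq:main}
 I(P,\Gamma)\leq C_\eps\bigl(m^{2/3}n^{2/3}+m^{1/2+\eps}n^{5/6}+m+n\bigr).
\end{equation}
\end{theorem}

Hence the largest number of incidences between $n$ points and $n$ circles is
$n^{4/3+o(1)}$. For every $\kappa>0$, circles obey the Szemer\'edi--Trotter
bound $O_\kappa(m^{2/3}n^{2/3}+m)$ as soon as $m\geq n^{1+\kappa}$. For
parabolas, all exponents in \eqref{eq:main} are optimal up to $\eps$.

The theorem follows from a bound on lenses. From now on, a \emph{curve} is a
parabola or an open upper semicircle, and all curves in one statement are of
the same kind. We identify a curve with the function whose graph it is. A
\emph{$k$-fold lens} consists of $k$ different curves and a compact interval
in their common domain, at both endpoints of which the curves agree. The
interval may be a single point, and in this case we require that the
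derivatives agree as well. A lens marks an arc on each of its curves. An
indexed family of lenses is \emph{non-overlapping} if every point of every
curve lies in at most two of the arcs marked on that curve.

\begin{theorem}\label{thm:lenses}
For every $\eps>0$ there are $k$ and $C$ such that a non-overlapping family
of $k$-fold lenses formed from $n$ curves has at most $Cn^{4/3+\eps}$
members.
\end{theorem}

In particular, this bounds the number of tangencies of $k$ curves at a time.

\subsection{History}
Szemer\'edi and Trotter \cite{ST} proved the sharp bound
$O(m^{2/3}n^{2/3}+m+n)$ for lines. It is a long-standing conjecture that
essentially the same bound holds for circles, see \cite[Chapter~7]{BMP}. The
earlier work on this problem includes
\begin{itemize}
\item the bound $O(m^{3/5}n^{4/5}+m+n)$ of Clarkson, Edelsbrunner, Guibas,
Sharir and Welzl \cite{CEGSW};
\item the crossing number method of Sz\'ekely \cite{Szekely} and the first
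bounds on lenses by Tamaki and Tokuyama \cite{TT};
\item the bound
\begin{equation}\label{eq:old}
 O\bigl(m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n\bigr),
\end{equation}
proved with an $\eps$-loss by Aronov and Sharir \cite{AS02}. The loss was
reduced in \cite{ANPPSS} and \cite{MT}, and removed by Janzer, Janzer,
Methuku and Nagy \cite{JJMN};
\item bounds with exponent $3/2$ for tangencies of algebraic curves by
Ellenberg, Solymosi and Zahl \cite{ESZ}, for their lenses by Sharir and Zahl
\cite{SZ}, and for $k$-fold lenses of circles by Ezra, Raz, Sharir and Zahl
\cite{ERSZ}.
\end{itemize}

To our knowledge, \eqref{eq:old} is the best previous bound, both for circles
and for parabolas. It gives $n^{15/11}$ for $m=n$, and the
Szemer\'edi--Trotter bound for $m\geq n^{5/4}$. Theorem~\ref{thm:main}
improves it by a power of $n$ for $m=n^\alpha$ and every
$\alpha\in(\frac13,\frac54)$.

Some questions remain open. For circles and $m<n$, the term $m^{1/2}n^{5/6}$
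is conjecturally unnecessary. Our proof cannot remove it, since it does not
distinguish circles from parabolas. We also do not prove
Theorem~\ref{thm:lenses} with $k=2$.

\subsection{Main steps}
The strategy resembles OpenAI's proof of the sharp filling inequality in
CAT(0) spaces \cite{OAI}, in the form given by Lytchak \cite{Lytchak}. There,
a counterexample is first replaced by an extremal object for a penalized
functional. A center is then selected with the help of a variance inequality
at a barycenter. Finally, extremality is tested both infinitesimally and on
concentrating competitors, and the two tests are incompatible with the
variance bound. We take analogous steps for measures on families of lenses.
Entropy takes the place of mass, and the CAT(0) space is the symmetric space
of $SL_3(\R)$. We use an extremal object and a barycenter as in \cite{OAI,Lytchak}, but none of their
theorems.

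Define the \emph{bend} $s(F)$ of a curve as follows. For a parabola, it is
$F''$. For a semicircle with center $(\xi_0,\zeta_0)$ and radius $\rho$, it is
$2(\rho-\xi_0)$. Consider a family $\Omega$ of $r$-fold lenses, and let
$F_1^\omega,\dots,F_r^\omega$ be the curves of $\omega\in\Omega$. We call
$\Omega$ \emph{layered} if there are $s_0\in\R$ and numbers $0<a_j\leq b_j$
with
\begin{equation}\label{eq:layered}
 2b_j\leq a_{j+1}\quad(j<r),\qquad
 |s(F_j^\omega)-s_0|\in[a_j,b_j]\quad(\omega\in\Omega,\ j\leq r).
\end{equation}
After the preliminaries of Section~\ref{sec:prelim}, we reduce both theorems
in Section~\ref{sec:reduction} to the following statement.

\begin{proposition}\label{prop:layered}
For every $c\in(1,4)$ there are $r$ and $C$ such that a layered
non-overlapping family of $r$-fold lenses formed from $n$ curves has at most
$Cn^{c/(c-1)}$ members.
\end{proposition}

In Section~\ref{sec:extremal} we assume that this fails and construct an
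extremal probability measure on $\Omega$. It comes with partitions $\Pi_j$
whose classes consist of lenses sharing their $j$-th curve, and every
function $\phi$ on $\Omega$ satisfies
\begin{equation}\label{eq:intro-var}
 \Var(\phi)\leq\frac cr\sum_{j=1}^r\Var(\phi\mid\Pi_j).
\end{equation}
With respect to this measure, a lens behaves like a tangency of parabolas.
It therefore determines a point and a line through it, that is, a flag in the
projective plane.

In Section~\ref{sec:center} we move the barycenter of these flags to the
origin. If a flag is written as a pair of orthogonal unit vectors
$\hat u,\hat v\in\R^3$, then the matrix $W=\hat u\hat u^T-\hat v\hat v^T$ now
has variance almost $2$. On a set of flags with a common point or a common
line, the variance of $W$ is at most $\frac12$. The ratio $4$ of these numbers
contradicts \eqref{eq:intro-var}, provided that most curves look like points
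or like lines from our center.

Sections~\ref{sec:jets} and \ref{sec:scales} verify this proviso. If a parabola
visibly bends between two flags, then its bend is determined, up to a bounded
factor, by one of the flags and a certain scale attached to the other. By
testing extremality on concentrated measures, we show that this scale has
essentially only boundedly many values. Because of \eqref{eq:layered}, only
boundedly many of the $r$ curves of a typical lens can then bend visibly.
Section~\ref{sec:completion} completes the proof, and
Section~\ref{sec:optimal} contains the matching examples.

Several ingredients have a history of their own. Testing a second variation at
a center of mass goes back to Hersch \cite{Hersch} and was used for sharp
inequalities by Frank and Lieb \cite{FL}. Our normalization is a version for
flags of the radial isotropic position of Barthe \cite{Barthe} and Forster
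\cite{Forster}, which has been applied to configurations in \cite{DSW} and
\cite{dBP}. The passage from an entropy inequality to a variance inequality
is familiar from Ahlswede and G\'acs \cite{AG}.

\section{Notation and preliminaries}\label{sec:prelim}

Let $\mu$ be a probability measure on a finite set, $\Pi$ a partition of this
set, and $Y$ a function on it. We write $H(Y)$, $H(\Pi)$ and $H(Y\mid\Pi)$ for
the Shannon entropies, with natural logarithms. If $Y$ is the identity, we
write $H(\mu)$ and $H(\mu\mid\Pi)=H(\mu)-H(\Pi)$. For a function $\phi$ with
values in a Euclidean space, put
\[
 \Var(\phi)=\E|\phi-\E\phi|^2,\qquad
 \Var(\phi\mid\Pi)=\E|\phi-\E(\phi\mid\Pi)|^2 .
\]
Matrices carry the Hilbert--Schmidt norm, and $\br{x}=\sqrt{1+x^2}$.

A semialgebraic set has \emph{complexity} at most $N$ if it is a Boolean
combination of at most $N$ polynomial inequalities of degree at most $N$. The
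coefficients play no role. The complexity of a map is that of its graph. By
the Tarski--Seidenberg theorem, the complexity of an image, a preimage or a
composition is bounded in terms of the complexities of the data.

We use the cylindrical algebraic decomposition in the following form
\cite[Chapters~5 and~11]{BPR}. Let $S\subset\R^3$ have complexity at most $N$.
Then $\R^3$ has a partition into $O_N(1)$ semialgebraic cells of complexity
$O_N(1)$, such that $S$ is a union of cells. The projections of two cells to
$\R^2$ are equal or disjoint. If two different cells have the same projection,
then one of them lies above the other over every point of this projection.

A \emph{jet} is a point $z=(x,y,p)\in\R^3$. The jets of a function $f$ are the
points $(x,f(x),f'(x))$. The next lemma comes from Laguerre geometry.

\begin{lemma}\label{lem:contact}
For each of the two kinds of curves there is a semialgebraic map
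$\Theta:\R^3\to\R^3$ which sends the jets of every curve $F$ injectively to
jets of a polynomial $f$ with $f''=s(F)$. The curves of a lens have pairwise
different bends.
\end{lemma}

\begin{proof}
For parabolas, let $\Theta$ be the identity. Two parabolas of equal bend differ
by an affine function, so they cannot belong to the same lens.

For semicircles, define $\Theta(\xi,\zeta,\sigma)=(x,y,p)$ by
\[
 x=\sigma+\sqrt{1+\sigma^2},\qquad y=\xi(1-x^2)+2\zeta x,\qquad
 p=2\zeta-2\xi x.
\]
At the point $(\xi_0+\rho\cos\vartheta,\zeta_0+\rho\sin\vartheta)$,
$0<\vartheta<\pi$, the semicircle has slope $\sigma=-\cot\vartheta$. Thus
$x=\tan(\vartheta/2)$, and substitution gives $y=f(x)$ and $p=f'(x)$ for
\[
 f(x)=\xi_0(1-x^2)+2\zeta_0x+\rho(1+x^2).
\]
By Rolle's theorem, two semicircles of a lens have the same $\vartheta$ at some
common abscissa $(\xi_0-\rho)+\rho(1+\cos\vartheta)$. If their bends are equal,
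then they have the same $\rho$ and the same $\xi_0$. Since they meet, they
coincide.
\end{proof}

The following lemma lets us treat lenses as tangencies. Its idea is due to
Aronov and Sharir \cite{AS18} and to Sharir and Zahl \cite{SZ}.

\begin{lemma}\label{lem:cuts}
Let $S\subset\R^3$ have complexity at most $N$. One can choose $O_N(1)$ cut
points on every curve so that the following holds. If $F,G$ belong to a lens
with interval $J$ and have no cut points over $J$, then the jets of $F$ and
$G$ over $J$ either all lie in $S$ or all lie outside $S$.
\end{lemma}

\begin{proof}
Take a decomposition as above. The set of $\xi$ at which the jet of a curve
lies in a given cell is a union of $O_N(1)$ points and intervals. Cut the
curve over all their endpoints.

The jets of $F$ over $J$ then lie in a single cell, and so do those of $G$. We
claim that the two cells are equal. This is clear if $J$ is a point. In
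general, they have the same projection, because $F$ and $G$ meet over $J$.
Suppose that the cell of $F$ lies above that of $G$. Then $F-G$ has a positive
derivative at each of its zeros in $J$. This is impossible, as $F-G$ vanishes
at both endpoints.
\end{proof}

\section{Reduction to layered families}\label{sec:reduction}

\begin{lemma}\label{lem:lacunary}
A finite set of at least $4^N$ real numbers contains different elements
$s_0,t_1,\dots,t_N$ with $|t_{i+1}-s_0|\geq2|t_i-s_0|$ for $1\leq i<N$.
\end{lemma}

\begin{proof}
The case $N=0$ is trivial. For $N\geq1$, let $\ell>0$ be the length of the
convex hull of the set. One of its closed quarters contains at least $4^{N-1}$
elements, and we choose $s_0,t_1,\dots,t_{N-1}$ there by induction. Let $t_N$
be an endpoint of the convex hull at distance at least $\ell/2$ from $s_0$.
\end{proof}

\begin{lemma}
Proposition~\ref{prop:layered} implies Theorem~\ref{thm:lenses}.
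\end{lemma}

\begin{proof}
Choose $c\in(1,4)$ with $\gamma:=c/(c-1)=\frac43+\frac\eps2$, and take $r,C$
from the proposition. Put
\[
 R=4^{6r},\qquad d=\lceil2r/\eps\rceil,\qquad k=R^d,\qquad
 B=\lceil n^{1/d}\rceil.
\]
Number the curves from $0$ to $n-1$ in order of nondecreasing bend, and write
the numbers with $d$ digits in base $B$. A \emph{block} of level $i$ is the set
of curves with prescribed first $i$ digits. Its \emph{children} are the at
most $B$ blocks of level $i+1$ contained in it.

Given a $k$-fold lens, there is a block $Q$ such that at least $R$ children of
$Q$ contain a curve of the lens. Otherwise the lens would have at most
$(R-1)^d$ curves. Select one curve of the lens in each of $R$ children. Their
bends are different by Lemma~\ref{lem:contact}. Apply
Lemma~\ref{lem:lacunary} with $N=6r$ and keep $3r$ of the numbers $t_i$ lying
on the same side of $s_0$. We call them $t_1,\dots,t_{3r}$ again. Let $Q_j$ be
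the child from which the curve of bend $t_{3j-1}$ was selected. All bends in
$Q_j$ lie between $t_{3j-2}$ and $t_{3j}$. Thus \emph{all} curves of
$Q_1,\dots,Q_r$ satisfy \eqref{eq:layered}, with $a_j=|t_{3j-2}-s_0|$ and
$b_j=|t_{3j}-s_0|$. Assign $(Q;Q_1,\dots,Q_r)$ to the lens, and retain only its
$r$ selected curves in $Q_1,\dots,Q_r$.

The lenses with the same assignment form a layered non-overlapping family, so
there are at most $C|Q|^\gamma$ of them. The blocks of one level are disjoint.
Hence the total number of lenses is at most
$dB^rCn^\gamma\leq d\,2^rCn^{4/3+\eps}$.
\end{proof}

The next deduction follows \cite{Szekely,AS02}.

\begin{lemma}
Theorem~\ref{thm:lenses} implies Theorem~\ref{thm:main}.
\end{lemma}

\begin{proof}
Implicit constants depend only on $\eps$. We first show that
\begin{equation}\label{eq:first}
 I(P,\Gamma)=O\bigl(m^{2/3}n^{2/3}+m+n^{4/3+\eps}\bigr).
\end{equation}
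A circle consists of two open semicircles and two further points. By
reflection, it suffices to prove \eqref{eq:first} for curves in our sense.

Call an arc of a curve between consecutive points of $P$ an \emph{edge}. There
are at least $I(P,\Gamma)-n$ edges. Take $k$ from Theorem~\ref{thm:lenses}.
Split the edges with a given pair of endpoints into groups of size $k$, leaving
fewer than $k$ over. The groups form a non-overlapping family of $k$-fold
lenses, so they contain $O(n^{4/3+\eps})$ edges. At most $ke$ edges are left
over, where $e$ is the number of pairs of endpoints. One edge for each pair
gives a drawing of a simple graph with at most $n^2$ crossings. By the crossing
lemma (see \cite{Szekely}), either $e\leq4m$ or $e^3\leq64m^2n^2$. This proves
\eqref{eq:first}, and therefore \eqref{eq:main} for $m\geq n$.

Three points lie on at most one member of $\Gamma$. Hence
$I(P,\Gamma)\leq2n+3\binom m3$, which settles the case $n\geq m^3$.

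Now let $m<n<m^3$. Represent the members of $\Gamma$ by their coefficient
vectors in $\R^3$. The members through a point of $P$ then lie in a plane. Put
$w=\lceil m^{3/2}n^{-1/2}\rceil$, so that $2\leq w\leq m$. By Matou\v sek's
partition theorem \cite{Matousek}, $\Gamma$ splits into sets $\Gamma_i$ with
$w\leq|\Gamma_i|<2w$, contained in simplices $\Delta_i$, such that each plane
crosses $O((n/w)^{2/3})$ of the simplices. Here, to cross means to meet without
containing. If $m_i$ of our planes cross $\Delta_i$, then
$\sum m_i=O(m(n/w)^{2/3})=O(n)$. At most two of our planes contain $\Delta_i$,
since $|\Gamma_i|\geq2$. There are at most $n/w$ sets $\Gamma_i$, so
\eqref{eq:first} and H\"older's inequality give
\[
 I(P,\Gamma)\leq2n+\sum_iO\bigl((m_iw)^{2/3}+m_i+w^{4/3+\eps}\bigr)
 =O(nw^{1/3+\eps})=O(m^{1/2+\eps}n^{5/6}).\qedhere
\]
\end{proof}

\section{The extremal measure and setting}\label{sec:extremal}

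We begin the proof of Proposition~\ref{prop:layered}. Fix $c\in(1,4)$ and
$\eta\in(0,1)$ with
\begin{equation}\label{eq:eta}
 c\,\bigl(\tfrac12+18\eta\bigr)<2 .
\end{equation}
Three large constants $D$, $r$ and $K$ will be chosen in this order, depending
only on $c$ and $\eta$. We write $o(1)$ for a quantity which tends to zero as
$K\to\infty$, with $c,\eta,D,r$ fixed, uniformly over all families of lenses.

Let $\Omega\neq\emptyset$ be a layered non-overlapping family of $r$-fold lenses
formed from $n$ curves. Consider a probability measure $\mu$ on $\Omega$ and a
tuple $A=(A_1,\dots,A_r)$ of subsets of $\Omega$. Define the partition $\Pi_j$
of $\Omega$ as follows. Two lenses of $A_j$ lie in the same class if they have
the same $j$-th curve. Each lens outside $A_j$ forms a class by itself. Put
\begin{equation}\label{eq:functional}
 \Phi(\mu,A)=\frac cr\sum_{j=1}^r\bigl(H(\mu\mid\Pi_j)-K\mu(A_j)\bigr)-H(\mu).
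\end{equation}

It suffices to prove that $\Phi\leq0$. Indeed, for the uniform measure and
$A_j=\Omega$ we have $H(\Pi_j)\leq\log n$. In this case $\Phi\leq0$ gives
$c\,(\log|\Omega|-\log n-K)\leq\log|\Omega|$, that is,
\[
 |\Omega|\leq(e^Kn)^{c/(c-1)}.
\]

Assume therefore that $\Phi$ takes a positive value. Since $\Omega$ is finite,
the maximum of $\Phi$ is attained. We fix a maximizer $(\mu,A)$ until the end of
Section~\ref{sec:completion}, and we discard all lenses of measure zero.

\begin{proposition}\label{prop:variational}
The maximizer has the following properties.
\begin{enumerate}
\item If $\omega\in A_j$ and $Q\in\Pi_j$ is its class, then
$\mu(\omega)\leq e^{1-K}\mu(Q)$.
\item Every function $\phi$ from $\Omega$ to a Euclidean space satisfies
\begin{equation}\label{eq:variance}
 \Var(\phi)\leq\frac cr\sum_j\Var(\phi\mid\Pi_j).
\end{equation}
\item Every function $Y$ on $\Omega$ satisfies
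\begin{equation}\label{eq:entropy}
 H(Y)\leq\frac cr\sum_jH(Y\mid\Pi_j).
\end{equation}
\item Every lens belongs to at least one $A_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $t=\mu(\omega)/\mu(Q)$. Removing $\omega$ from $A_j$ decreases
$H(\mu\mid\Pi_j)$ by
\[
 \mu(Q)\Bigl(t\log\frac1t+(1-t)\log\frac1{1-t}\Bigr)
 \leq\mu(\omega)\Bigl(\log\frac1t+1\Bigr),
\]
and it decreases $K\mu(A_j)$ by $K\mu(\omega)$. Maximality gives
$K\leq\log(1/t)+1$.

(2) We may assume that $\phi$ is real-valued with mean zero. Along the measures
$(1+t\phi)\mu$, the second derivative of $H(\mu)$ at $t=0$ is $-\E\phi^2$. That
of $H(\Pi_j)$ is $-\E\bigl(\E(\phi\mid\Pi_j)^2\bigr)$, and $\mu(A_j)$ is affine
in $t$. So the second derivative of $\Phi$ equals
$\Var(\phi)-\frac cr\sum_j\Var(\phi\mid\Pi_j)$. At a maximum it is nonpositive.

(3) Let $\mu_y$ be $\mu$ conditioned on $\{Y=y\}$. By the chain rule for entropy,
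\[
 0\leq\Phi(\mu,A)-\sum_y\mu(Y=y)\,\Phi(\mu_y,A)
 =\frac cr\sum_jH(Y\mid\Pi_j)-H(Y).
\]

(4) If $\omega$ lies in no $A_j$, apply (2) to the indicator function of
$\omega$. The right-hand side vanishes. Hence $\mu$ is a Dirac measure, and
$\Phi(\mu,A)\leq0$, contrary to our assumption.
\end{proof}

Compose the map $\Theta$ of Lemma~\ref{lem:contact} with
$(x,y,p)\mapsto(x,\,y-s_0x^2/2,\,p-s_0x)$, and call the result $\Theta$ again. It
sends the jets of $F_j^\omega$ injectively to jets of a polynomial $f$ with
\begin{equation}\label{eq:bends}
 |f''|\in[a_j,b_j].
\end{equation}
For $\omega\in A_j$, let $z_j(\omega)$ be the $\Theta$-image of the jet of
$F_j^\omega$ at the left endpoint of the interval of $\omega$. Put
$z(\omega)=z_i(\omega)$, where $i$ is the least index with $\omega\in A_i$. For
$\omega\notin A_j$, put $z_j(\omega)=z(\omega)$.

On a class of $\Pi_j$ inside $A_j$, the values of $z_j$ are jets of a single
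polynomial satisfying \eqref{eq:bends}. Each value is taken at most twice there,
as $\Omega$ is non-overlapping. Sets of bounded complexity hardly distinguish
the maps $z_j$ from $z$:

\begin{lemma}\label{lem:tangent}
Let the complexity of $S\subset\R^3$ be bounded independently of $K$ and
$\Omega$. Then, outside a set of $\mu$-measure $o(1)$, we have
$\mathbf 1_S\circ z_j=\mathbf 1_S\circ z$ for all $j$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cuts} to $\Theta^{-1}(S)$. We obtain at most $N$ cut points
on each curve, with $N$ independent of $K$ and $\Omega$. The conclusion can fail
for $\omega$ only if, for some $j$ with $\omega\in A_j$, the arc of $\omega$ on
$F^\omega_j$ contains a cut point. A class of $\Pi_j$ contains at most $2N$ such
lenses. By Proposition~\ref{prop:variational}(1), the exceptional set has
measure at most $2Nre^{1-K}$.
\end{proof}

\section{The choice of center}\label{sec:center}

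To a jet $(x,y,p)$ we attach the vectors
\[
 u=(1,x,y),\qquad v=(y-xp,\,p,\,-1).
\]
They are homogeneous coordinates of the point $(x,y)$ and of the line of slope
$p$ through it, and $u\cdot v=0$. Put
\[
 U=|u|,\quad V=|v|,\quad \hat u=u/U,\quad \hat v=v/V,\qquad
 W=\hat u\hat u^T-\hat v\hat v^T .
\]
Then $U\geq\br x$, $V\geq\br p$ and $|W|^2=2$.

An invertible lower triangular matrix $g$ with $g_{11}=1$ acts on the points
$(1,x,y)$ as an affine map preserving the vertical direction. The induced map on
jets is affine. It replaces $u$ by $gu$ and $v$ by a multiple of $g^{-T}v$, and
it multiplies the second derivatives of all quadratic polynomials by the same
nonzero number. If we compose $\Theta$ with such a map and multiply all
$a_j,b_j$ by the corresponding factor, then Section~\ref{sec:extremal} remains
valid.

\begin{lemma}\label{lem:center}
After such a change of coordinates, $\Var(W\circ z)\geq2-o(1)$.
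\end{lemma}

\begin{proof}
We regard $\hat u,\hat v$ as functions on $\Omega$ by means of $z$. Put
$\theta=2re^{1-K}$. A polynomial of degree two has at most one jet with a
prescribed point, and at most one with a prescribed line. By
Proposition~\ref{prop:variational}(1), each value of $\pm\hat u$ and each value of
$\pm\hat v$ therefore has probability at most $\theta$. For $g\in GL_3(\R)$, put
\[
 \Psi(g)=\E\log|g\hat u|+\E\log|g^{-T}\hat v|
 +2\theta\log\bigl(|g|\,|g^{-1}|\bigr).
\]
This function does not change if $g$ is multiplied from the left by an
orthogonal matrix or by a scalar.

Let $\sigma_1\geq\sigma_2\geq\sigma_3$ be the singular values of $g$, and let $e$
be a unit vector with $|ge|=\sigma_3$. Then $|g\hat u|\geq\sigma_2|\hat u\times e|$.
As $\Omega$ is finite, there is $\kappa\in(0,1)$, independent of $e$, such that
$|\hat u\times e|\geq\kappa$ for all but at most one value of $\pm\hat u$. For the
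exceptional value we use $|g\hat u|\geq\sigma_3$. The same argument applies to
$g^{-T}$ and $\hat v$, and we get
\begin{align*}
 \E\log|g\hat u|&\geq\log(\kappa\sigma_2)-\theta\log(\sigma_2/\sigma_3),\\
 \E\log|g^{-T}\hat v|&\geq\log(\kappa/\sigma_2)-\theta\log(\sigma_1/\sigma_2).
\end{align*}
Hence $\Psi(g)\geq2\log\kappa+\theta\log(\sigma_1/\sigma_3)$, and $\Psi$ attains
its minimum. By the Gram--Schmidt process, we may take a lower triangular
minimizer $g$ with $g_{11}=1$. We use it to change coordinates.

Differentiating $\Psi(e^{tS}g)$ at $t=0$ for all symmetric matrices $S$ gives, in
the new coordinates,
\[
 \E(W\circ z)+2\theta\Bigl(\frac{gg^T}{|g|^2}
 -\frac{g^{-T}g^{-1}}{|g^{-1}|^2}\Bigr)=0 .
\]
Thus $|\E(W\circ z)|\leq4\theta$ and $\Var(W\circ z)\geq2-16\theta^2$.
\end{proof}

We keep these coordinates for the rest of the proof.

\begin{remark}
Up to a constant factor, $\log|g\hat u|+\log|g^{-T}\hat v|$ is a Busemann function
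on the CAT(0) space $SO(3)\backslash SL_3(\R)$, and $W$ is its gradient. So our
center is an approximate barycenter of a measure at infinity.
\end{remark}

\section{Two jets on a parabola}\label{sec:jets}

This section is independent of the measure $\mu$. Put $\delta=\eta/20$ and define
two functions of a jet by
\[
 U_*=\begin{cases}U,&V\geq\delta\,U\br p,\\ 1,&\text{otherwise},\end{cases}
 \qquad
 V_*=\begin{cases}V,&U\geq\delta\,V\br x,\\ 1,&\text{otherwise}.\end{cases}
\]
Their complexity is bounded by an absolute constant. In both lemmas below,
$L>1$ is a sufficiently large constant depending only on $\eta$, and $f$ is a
polynomial with constant second derivative $s\neq0$.

\begin{lemma}\label{lem:variation}
The values of $U_*$ on the jets of $f$ are covered by four intervals of the form
$[t,Lt]$. The same holds for $V_*$.
\end{lemma}

\begin{proof}
Parametrize the jets by $x$. Then
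\[
 \dot u=(0,1,p),\qquad u\times\dot u=-v,\qquad
 \dot v=s\,(-x,1,0),\qquad v\times\dot v=s\,u .
\]
So the spherical curves $\hat u$ and $\hat v$ have speeds $V/U^2$ and $|s|U/V^2$.
The coordinates of $u$, and also those of $v$, are linearly independent
polynomials of degree at most two. Hence both curves meet each great circle at
most twice. By Crofton's formula, both have length at most $2\pi$.

On the set $\{V\geq\delta U\br p\}$ we have
\[
 \Bigl|\frac d{dx}\log U\Bigr|\leq\frac{\br p}U\leq\frac1\delta\cdot\frac V{U^2}.
\]
Thus $\log U$ varies by at most $2\pi/\delta$ on each component of this set. There
are at most three components, since $V^2-\delta^2U^2\br p^2$ is a polynomial of
degree six in $x$ with negative leading coefficient. Outside the set, $U_*=1$. The
proof for $V_*$ is the same, using
$|\frac d{dx}\log V|\leq|s|\br x/V\leq\delta^{-1}|s|U/V^2$ on
$\{U\geq\delta V\br x\}$.
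\end{proof}

In the next lemma, primes mark the quantities attached to the second jet.

\begin{lemma}\label{lem:two-jets}
Let $(x,y,p)$ and $(x',y',p')$ be jets of $f$ with
$|\hat u\cdot\hat v'|\geq\eta$. Then $|s|$ lies within a factor $L$ of one of the
numbers
\begin{equation}\label{eq:list}
 \frac{V'}{\br{x'}^2}\cdot U_*,\qquad
 \frac{\br p^2}{U}\cdot\frac1{V_*'},\qquad
 \frac1U\cdot V_*',\qquad
 \frac{\br p}{U}.
\end{equation}
\end{lemma}

\begin{proof}
We write $\sim$ for equality up to a factor bounded in terms of $\eta$. Put
$h=x'-x$ and $l=p'-p=sh$. Since $f$ is quadratic,
\begin{equation}\label{eq:quadratic}
 y'-y=\tfrac12h(p+p'),\qquad (y-xp)-(y'-x'p')=\tfrac12l(x+x'),
\end{equation}
and $u\cdot v'=-hl/2$. Therefore,
\begin{equation}\label{eq:hl}
 2\eta\,UV'\leq|hl|\leq2\,UV'.
\end{equation}
We first prove two implications:
\begin{align}
 |l|\leq4V'\ \text{ and }\ |x+x'|\geq\tfrac12|h|
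 &\quad\Longrightarrow\quad U\sim U_*,\label{eq:impl1}\\
 |h|\leq4U\ \text{ and }\ |p+p'|\geq\tfrac12|l|
 &\quad\Longrightarrow\quad V'\sim V'_*.\label{eq:impl2}
\end{align}
In \eqref{eq:impl1} we may assume $U\geq4/\eta$, because $1\leq U_*\leq U$. Then
\eqref{eq:quadratic} and \eqref{eq:hl} give $V\geq|hl|/4-V'\geq\eta UV'/4$.
Moreover, $\br p\leq\br{p'}+|l|\leq5V'$. Hence $V\geq\delta U\br p$ and $U_*=U$. In
\eqref{eq:impl2} we may assume $V'\geq4/\eta$. Then
$U'\geq|hl|/4-U\geq\eta UV'/4$ and $\br{x'}\leq\br x+|h|\leq5U$. Hence
$U'\geq\delta V'\br{x'}$ and $V'_*=V'$.

\emph{Case 1: $|h|>4U$.} Here $|x|\leq U<|h|/4$. So $|x+x'|\geq|h|/2$ and
$\br{x'}\sim|h|$. By \eqref{eq:hl} we have $|l|\leq V'/2$, and \eqref{eq:impl1}
applies. Thus $|s|=|hl|/h^2\sim U_*V'/\br{x'}^2$.

\emph{Case 2: $|l|>4V'$.} Here $|p'|\leq V'<|l|/4$. So $|p+p'|\geq|l|/2$ and
$\br p\sim|l|$. By \eqref{eq:hl} we have $|h|\leq U/2$, and \eqref{eq:impl2}
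applies. Thus $|s|=l^2/|hl|\sim\br p^2/(UV'_*)$.

\emph{Case 3: $|h|\leq4U$ and $|l|\leq4V'$.} Now \eqref{eq:hl} gives $|h|\sim U$ and
$|l|\sim V'\geq1$, so $|s|\sim V'/U$. If $|p+p'|\geq|l|/2$, then
$|s|\sim V'_*/U$ by \eqref{eq:impl2}. Otherwise $|l|/4\leq|p|\leq3|l|/4$. Then
$\br p\sim V'$ and $|s|\sim\br p/U$.
\end{proof}

\section{Concentration of scales}\label{sec:scales}

We return to the extremal measure. By Lemma~\ref{lem:variation}, the functions
$U_*$ and $V_*$ have few scales on each curve. The entropy inequality
\eqref{eq:entropy} turns this into a statement about all of $\Omega$.

\begin{lemma}\label{lem:scales}
Let $T$ be $U_*$ or $V_*$, and let $D\geq2$ be an integer. There are positive
numbers $\tau_1,\dots,\tau_D$ such that, for every $j$,
\[
 \mu\Bigl(T\circ z_j\notin\bigcup_i[\tau_i/L,\,L\tau_i]\Bigr)
 \leq\frac7{\log D}+o(1).
\]
\end{lemma}

\begin{proof}
Let $\tau_i$ be the least number with $\mu(T\circ z\leq\tau_i)\geq i/D$. Each
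component of $\R\setminus\{\tau_1,\dots,\tau_D\}$ then contains $T\circ z$ with
probability at most $1/D$. Label these components by positive integers. Define a
function $Y$ on the space of jets as follows. Put $Y=0$ where
$T\in\bigcup_i[\tau_i/L,L\tau_i]$. Elsewhere, let $Y$ be the label of the component
containing $T$. Then
\begin{equation}\label{eq:lower-entropy}
 H(Y\circ z)\geq\mu(Y\circ z\neq0)\log D .
\end{equation}

An interval $[t,Lt]$ of values of $T$ produces at most one nonzero value of $Y$.
Indeed, it either lies in one component, or it contains some $\tau_i$ and lies in
$[\tau_i/L,L\tau_i]$. By Lemma~\ref{lem:variation}, the function $Y\circ z_j$ takes
at most five values on each class of $\Pi_j$.

The function $Y$ has at most $D+2$ level sets, whose complexity is bounded in terms
of $D$. By Lemma~\ref{lem:tangent}, $\mu(Y\circ z\neq Y\circ z_j)=o(1)$. Fano's
inequality gives $H(Y\circ z\mid Y\circ z_j)=o(1)$, and so
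\[
 H(Y\circ z\mid\Pi_j)\leq H(Y\circ z\mid Y\circ z_j)+H(Y\circ z_j\mid\Pi_j)
 \leq\log5+o(1).
\]
By \eqref{eq:entropy}, $H(Y\circ z)\leq4\log5+o(1)$. Since $4\log5<7$, the claim
follows from \eqref{eq:lower-entropy}.
\end{proof}

Consider the following random triple $(j,\omega,\omega')$. Choose $j$ uniformly
from $\{1,\dots,r\}$, and choose a class $Q\in\Pi_j$ with probability $\mu(Q)$. Then
choose $\omega$ and $\omega'$ independently according to $\mu$ conditioned on $Q$.
Given $j$, each of $\omega,\omega'$ has distribution $\mu$. We attach unprimed
quantities to the jet $z_j(\omega)$ and primed ones to $z_j(\omega')$.

The following result is the only place where we use the gaps between the layers.

\begin{proposition}\label{prop:orthogonal}
If $D$, $r$ and $K$ are sufficiently large, in this order, then
\[
 \E\,(\hat u\cdot\hat v')^2\leq4\eta^2 .
\]
\end{proposition}

\begin{proof}
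Let $\mathcal T$ consist of $1$, the numbers $\tau_i$ which Lemma~\ref{lem:scales}
provides for $U_*$ and for $V_*$, and their inverses. Thus $|\mathcal T|\leq4D+1$.
Consider the following four functions of a jet:
\[
 \mathcal M=\bigl\{\,V/\br x^2,\ \br p^2/U,\ 1/U,\ \br p/U\,\bigr\}.
\]
Let $S_j$ be the set of jets at which
\[
 \tau M\in[a_j/L^2,\,L^2b_j]\qquad
 \text{for some }\tau\in\mathcal T\text{ and }M\in\mathcal M .
\]
Its complexity is bounded in terms of $D$.

By \eqref{eq:layered}, $a_j\geq2^{j-i}b_i$ for $i<j$. So the intervals above with
indices $i<j$ can meet only if $j-i\leq4\log_2L$. Consequently, a jet belongs to
at most
\[
 N=4(4D+1)(4\log_2L+1)
\]
of the sets $S_j$. Hence $\sum_j\mu(z\in S_j)\leq N$, and Lemma~\ref{lem:tangent}
yields
\begin{equation}\label{eq:Sj}
 \Prob\bigl(z_j(\omega)\in S_j\bigr)=\Prob\bigl(z_j(\omega')\in S_j\bigr)
 \leq\frac Nr+o(1).
\end{equation}

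By Lemma~\ref{lem:scales}, each of $U_*$ and $V'_*$ lies within a factor $L$ of an
element of $\mathcal T$, except on an event of probability at most
$14/\log D+o(1)$. Suppose that we are outside this event and that
$|\hat u\cdot\hat v'|\geq\eta$. Then $\omega\neq\omega'$, so $Q\subset A_j$, and both
jets belong to one polynomial satisfying \eqref{eq:bends}. By
Lemma~\ref{lem:two-jets}, one of the two jets lies in $S_j$. Together with
\eqref{eq:Sj}, this shows that
\[
 \E\,(\hat u\cdot\hat v')^2\leq\eta^2+\frac{14}{\log D}+\frac{2N}r+o(1).
\]
The number $N$ depends only on $\eta$ and $D$. We choose $D$, then $r$, and then $K$
so that each of the last three terms is at most $\eta^2$.
\end{proof}

\section{The variance estimate and completion of the proof}\label{sec:completion}

\begin{lemma}\label{lem:matrices}
Let $X,Z$ be positive semidefinite symmetric $3\times3$ matrices of trace one, and
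put $t=\tr(XZ)$. Then $|X-Z|^2\geq\frac32-9\sqrt t$.
\end{lemma}

\begin{proof}
Let $\lambda_1\geq\lambda_2\geq\lambda_3$ and $\nu_1\geq\nu_2\geq\nu_3$ be the
eigenvalues of $X$ and $Z$. The rearrangement inequality for traces gives
\[
 1\geq t\geq\lambda_1\nu_3+\lambda_2\nu_2+\lambda_3\nu_1 .
\]
By symmetry, we may assume $\lambda_2\leq\sqrt t$. Since $\lambda_1\geq\frac13$, we
also have $\nu_3\leq3t$. Therefore,
\[
 |X|^2\geq\lambda_1^2\geq1-2(\lambda_2+\lambda_3)\geq1-4\sqrt t,\qquad
 |Z|^2\geq\tfrac12(1-\nu_3)^2\geq\tfrac12-3t .
\]
Hence $|X-Z|^2=|X|^2+|Z|^2-2t\geq\frac32-4\sqrt t-5t$.
\end{proof}

For a class $Q\in\Pi_j$, let $X_Q$ and $Z_Q$ be the conditional means on $Q$ of
$\hat u\hat u^T$ and $\hat v\hat v^T$, evaluated at $z_j$. Then $t_Q=\tr(X_QZ_Q)$ is
the conditional mean of $(\hat u\cdot\hat v')^2$, given $j$ and $Q$. Since $|W|^2=2$,
Lemma~\ref{lem:matrices} shows that
\[
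 \Var(W\circ z_j\mid\Pi_j)=\sum_{Q\in\Pi_j}\mu(Q)\bigl(2-|X_Q-Z_Q|^2\bigr)
 \leq\frac12+9\sum_{Q\in\Pi_j}\mu(Q)\sqrt{t_Q}.
\]
We average over $j$ and apply the Cauchy--Schwarz inequality and
Proposition~\ref{prop:orthogonal}. This gives
\begin{equation}\label{eq:upper}
 \frac1r\sum_j\Var(W\circ z_j\mid\Pi_j)\leq\frac12+18\eta .
\end{equation}

It remains to replace $z_j$ by $z$. The entries $W_{ab}$ are fixed rational
functions with values in $[-1,1]$. For a fixed integer $N\geq1$, apply
Lemma~\ref{lem:tangent} to the sets $\{W_{ab}\leq i/N\}$ with $|i|\leq N$. It shows
that the entries of $W\circ z$ and $W\circ z_j$ differ by at most $1/N$ outside a
set of measure $o(1)$. As $N$ is arbitrary, $\E|W\circ z-W\circ z_j|^2=o(1)$. The
seminorm $\Var(\,\cdot\mid\Pi_j)^{1/2}$ is dominated by the norm of $L^2(\mu)$. So
\eqref{eq:upper} also holds for $W\circ z$, up to an error $o(1)$.

Combining this with Lemma~\ref{lem:center} and the variational inequality
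\eqref{eq:variance}, we arrive at
\[
 2-o(1)\leq\Var(W\circ z)\leq\frac cr\sum_j\Var(W\circ z\mid\Pi_j)
 \leq c\,\bigl(\tfrac12+18\eta\bigr)+o(1).
\]
For large $K$ this contradicts \eqref{eq:eta}. Hence $\Phi\leq0$. This proves
Proposition~\ref{prop:layered} and, by Section~\ref{sec:reduction},
Theorems~\ref{thm:main} and~\ref{thm:lenses}.

\section{Optimality}\label{sec:optimal}

\subsection{Circles}
There are configurations of $m$ points and $n$ lines whose number of incidences
has order $m^{2/3}n^{2/3}+m+n$, see \cite{BMP}. An inversion with a generic center
turns the lines into circles. Thus \eqref{eq:main} is optimal for circles up to the
factor $m^\eps$ whenever $m\geq n$. For $m\geq n^{1+\kappa}$ it is optimal up to a
constant depending on $\kappa$.

\subsection{Parabolas}
The map $(x,y)\mapsto(x,y+x^2)$ turns non-vertical lines into parabolas, which
accounts for three terms of \eqref{eq:main}. The remaining term comes from a
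construction of Elekes \cite{Elekes}. For integers $q\geq2$ and $t\geq1$, take
\[
 P=\{1,\dots,q\}\times\{1,\dots,3q^2t\}
\]
and all parabolas $y=\alpha x^2+\beta x+\gamma$ with integer coefficients
$1\leq\alpha\leq t$, $1\leq\beta\leq qt$ and $1\leq\gamma\leq q^2t$. Then $m=3q^3t$
and $n=q^3t^3$, and the number of incidences is
\[
 qn=3^{-1/2}\,m^{1/2}n^{5/6}.
\]

\subsection{Lenses}
In the last example there are at least $q^4t^3/2$ arcs between consecutive points
of $P$. The heights of the two endpoints of such an arc differ by an integer
between $1$ and $3qt$, so there are at most $9q^4t^2$ pairs of endpoints. Fix $k$,
put $t=36k$, and split the arcs with equal endpoints into groups of size $k$. At
most $q^4t^3/4$ arcs are left over. We obtain a non-overlapping family of at least
$n^{4/3}/(144k^2)$ lenses, each of them $k$-fold. Hence the exponent $4/3$ in
Theorem~\ref{thm:lenses} cannot be lowered for any $k$.

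\end{document}
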